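# Sampling unlabelled planar graphs and approximately counting unlabelled subtrees in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sample an exactly uniform unlabelled planar graph on $n$ vertices in expected polynomial time, and give a fully polynomial randomized approximation scheme (FPRAS) for the number of such graphs. The same holds for graphs of any fixed treewidth. We also give an FPRAS for the number of non-isomorphic subtrees of a tree, which Goldberg and Jerrum proved #P-complete to compute. All three results follow from one theorem. It extends the method of de Colnet, Meel and Mathur for counting Mazurkiewicz traces to counting up to isomorphism.

## 1. Introduction

### Previous results

**Planar graphs.** Labelled planar graphs can be sampled uniformly in polynomial time (Bodirsky, Gröpl and Kang [5]; Fusy [14]). Forgetting the labels weights each isomorphism class by $1/|\mathrm{Aut}|$. This does not solve the unlabelled problem, since planar graphs typically have exponentially many automorphisms.

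Unlabelled samplers are known for subclasses: outerplanar graphs [8], 3-connected planar graphs [4], connected cubic planar graphs [7], and 2-connected planar graphs [6]. Work from 2026 gives a linear-time sampler for unlabelled rooted trees [28] and the asymptotic number of unlabelled cubic planar graphs [29]. For the class of all unlabelled planar graphs, I know of no earlier polynomial-time sampler, even an approximate one, and no FPRAS.

**Bounded treewidth.** Counting and sampling *labelled* graphs of treewidth at most $k$ was settled only recently [30]. I know of no unlabelled result for general $k$.

**Subtrees.** Let $s(T)$ be the number of isomorphism classes of subtrees of a tree $T$. Goldberg and Jerrum [17] proved in 2000 that computing $s(T)$ is #P-complete. I know of no earlier approximation scheme.

### New results

The integer $n$ is given in unary, and algorithms use fair random bits.

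**Theorem A.** An exactly uniform isomorphism class of $n$-vertex planar graphs can be sampled in expected polynomial time. The number of these classes has an FPRAS. Both statements also hold for connected planar graphs.

**Theorem B.** For each fixed $k\ge1$, the same holds for graphs of treewidth at most $k$.

**Theorem C.** There is an FPRAS for $s(T)$, with no restriction on the degrees or depth of $T$. An isomorphism class of subtrees can be sampled within total variation distance $\varepsilon$ of uniform in time $\mathrm{poly}(|T|,1/\varepsilon)$.

The polynomials are large and have not been optimized. Theorem A does not give an exact or asymptotic enumeration.

### Method and credit

De Colnet, Meel and Mathur [10] count the words of an automaton up to partial commutation. They sample each class only through a canonical derivation, and reuse samples between stages. They bound the resulting dependence by cut and paste, which works because a class can be cut in only polynomially many ways. Their work builds on [2]. The use of maximal common subderivations for tree-shaped derivations comes from Meel and de Colnet [22].

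The algorithms for grammars and tree automata [3, 22] count ordered objects, and the running time in [10] is exponential in the number of mutually commuting letters. Isomorphism allows unboundedly many parts to commute. Still, a *single* part can be cut from an unlabelled graph in only polynomially many ways, and we show that this suffices.

We must also handle repeated isomorphic parts, generate samples from exponentially many unordered combinations, and remove all sampling error. For the last step we use the conditioning idea of particle Gibbs sampling [1] and a standard rare brute-force correction (see [16]). Theorem C also uses Postnikov's root polytopes [25].

## 2. A general theorem

A *system* with parameter $K\ge2$ consists of the following data. "Polynomial" means polynomial in $K$.

- A finite set $U$ of *objects*, each with a unique encoding of polynomial length. It is the union of at most $K$ nonempty *families*, which may overlap. Each object has a *rank* in $\{1,\dots,K\}$, and all members of a family have the same rank.
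- For each object $t$, a multiset $\mathrm{ch}(t)$ of objects of smaller rank. Unfolding $\mathrm{ch}$ recursively gives the *canonical derivation* of $t$, a rooted tree whose nodes are labelled by objects. It must have at most $K$ nodes. Its set of labels, including $t$, is $\mathrm{sub}(t)$.
- For each family $L$, a finite set $\Omega_L$ of *recipes*. A recipe has a *product* in $L$ and a multiset of at most $K$ *ingredients*, which are objects of smaller rank. Each $t\in L$ has one designated *canonical recipe* in $\Omega_L$, with product $t$ and ingredients $\mathrm{ch}(t)$.

Membership in families, ranks, $\mathrm{ch}$, products, ingredients and canonical recipes must be computable in polynomial time.

Put $z(u)=\min\{|L|:u\in L\}$. For weights $w:U\to\mathbb Q_{\ge0}$, the weight of a recipe is the product of the weights of its ingredients, with multiplicity. Let $W_L(w)$ be the total weight of $\Omega_L$. We require four conditions for every family $L$.

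**(A1) Few recipes.** $|\Omega_L|\le K|L|$.

**(A2) Cut and paste.** Let $u_1,\dots,u_r$ be objects, not necessarily distinct. At most $|L|\prod_i K/z(u_i)$ members of $L$ have a canonical derivation containing pairwise incomparable nodes labelled $u_1,\dots,u_r$.

**(A3) Exchange.** There is a collection of *lines* in $\Omega_L$. A line consists of distinct recipes $\omega_c$, indexed by all members $c$ of some family, where $\omega_c$ has ingredients $b+c$ for a fixed multiset $b$. Each recipe lies on at most $K$ lines. For each recipe $\omega$ and each of its ingredients $c$, some line has $\omega_c=\omega$.

**(A4) Local oracle.** Given $w$ with explicitly listed support, we can estimate $W_L(w)$ within a factor $1\pm\eta$ with probability $1-\eta$. If $W_L(w)>0$, we can sample a recipe proportionally to its weight, within total variation distance $\eta$. The time is polynomial in $K$, the input length and $1/\eta$.

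The oracle is *exact* if it computes $W_L(w)$ exactly in polynomial time and samples exactly in expected polynomial time.

**Theorem 1.** Let $L$ be a family of a system satisfying (A1)–(A4).

(a) Given $\varepsilon\in(0,1)$, in time $\mathrm{poly}(K,1/\varepsilon)$ we can output random weights $\mu\ge0$ on $L$, with explicitly listed support, such that every fixed $f:L\to[0,1]$ satisfies
$$\Pr\Big[\Big|\sum_t f(t)\mu(t)-\sum_t f(t)\Big|>\varepsilon|L|\Big]\le\varepsilon .$$
In particular, $|L|$ has an FPRAS.

(b) If the oracle is exact and one member of $L$ is known, we can sample exactly uniformly from $L$ in expected polynomial time.

## 3. Proof of Theorem 1

Set
$$\beta=\frac{\varepsilon}{10K},\qquad R=\Big\lceil\frac{400K^{10}}{\beta^3}\Big\rceil,\qquad \rho=\frac{4K^3}{R},\qquad M=\frac{4K^2}{\beta}.$$
In this section, polynomial bounds may also depend on $1/\varepsilon$.

### 3.1 An ideal experiment

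A *calibration* assigns a number $N_L\ge0$ to each family. It is *safe* if $N_L\le|L|$ for all $L$. Define
$$\lambda(t)=R\sum_{L\ni t}1/N_L,\qquad\text{where }1/0=\infty.$$
A safe calibration has $\lambda(t)\ge R/z(t)$.

We define probabilities $p(t)$ by increasing rank, writing $p(A)=\prod_{u\in A}p(u)$. Round $\lambda(t)/p(\mathrm{sub}(t)\setminus\{t\})$ up to an integer power of two. Let $p(t)$ be the minimum of this number and $1$, and put $\pi(t)=p(\mathrm{sub}(t))$. Since $p(\mathrm{sub}(t)\setminus\{t\})\ge\prod_{c\in\mathrm{ch}(t)}\pi(c)$, we have
$$\min\Big\{\lambda(t),\prod_{c\in \mathrm{ch}(t)}\pi(c)\Big\}\le\pi(t)\le2\lambda(t),\qquad p(t)\le \frac{2\lambda(t)}{\prod_{c\in \mathrm{ch}(t)}\pi(c)}.\tag{1}$$

Toss one independent coin for each object $u$, with heads probability $p(u)$. An object $t$ is *present* if all coins in $\mathrm{sub}(t)$ show heads. Thus a part that occurs many times uses only one coin.

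Put $\mu(t)=1/\pi(t)$ if $t$ is present and $\mu(t)=0$ otherwise, and write $\mu(L)=\sum_{t\in L}\mu(t)$. Then
$$\mathbb E\,\mu(t)=1,\qquad \mathbb E\,\mu(t)\mu(t')=\frac1{p(\mathrm{sub}(t)\cap \mathrm{sub}(t'))}.\tag{2}$$

Lemmas 2–5 assume a fixed safe calibration.

**Lemma 2.** $\pi(t)\ge\min\{1,\ R/(Kz(t))\}$.

*Proof.* Apply the first inequality of (1) recursively. This gives pairwise incomparable nodes of the derivation of $t$, with labels $u_1,\dots,u_r$, such that
$$\pi(t)\ge\prod_i\lambda(u_i)\ge\prod_i R/z(u_i).$$
If $r=0$, then $\pi(t)=1$. Otherwise apply (A2) to a smallest family containing $t$. Since $t$ itself is counted, $1\le z(t)\prod_iK/z(u_i)$. Hence $\pi(t)\ge(R/K)^r/z(t)\ge R/(Kz(t))$. ∎

Call $u$ *uncertain* if $\pi(u)<1$. Say that $t$ *meets* a set $\Phi\subseteq U$ if $\mathrm{sub}(t)\cap\Phi$ contains an uncertain object. If $t$ does not meet $\Phi$, then $p(\mathrm{sub}(t)\cap\Phi)=1$.

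**Lemma 3.** If $|\Phi|\le2K$, then for every family $L$,
$$\sum_{t\in L,\ t\text{ meets }\Phi}\frac1{p(\mathrm{sub}(t)\cap\Phi)}\le\rho|L|.$$

*Proof.* Order objects by $u\preceq u'$ if $u\in\mathrm{sub}(u')$. For $t$ in the sum, let $A\ne\emptyset$ be the set of maximal uncertain objects in $\mathrm{sub}(t)\cap\Phi$. Every $v$ in this intersection with $p(v)<1$ is uncertain, and so lies below a member of $A$. By Lemma 2,
$$\frac1{p(\mathrm{sub}(t)\cap\Phi)}\le\prod_{u\in A}\frac1{\pi(u)}\le\prod_{u\in A}\frac{Kz(u)}R .$$
Nodes labelled by different members of $A$ are incomparable. By (A2), at most $|L|\prod_{u\in A}K/z(u)$ objects $t$ give the same $A$. The sum is therefore at most
$$|L|\sum_{\emptyset\neq A\subseteq\Phi}(K^2/R)^{|A|}\le|L|\big(e^{2K^3/R}-1\big)\le\rho|L|.\qquad∎$$

Say that $t$ and $t'$ *collide* if $t$ meets $\mathrm{sub}(t')$. Let $C_L$ be the sum of $\mu(t)\mu(t')$ over ordered colliding pairs in $L$, allowing $t=t'$.

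**Lemma 4.** We have $\mathbb E\,C_L\le\rho|L|^2$. For every $f:L\to[0,1]$, the variance of $\sum_t f(t)\mu(t)$ is at most $\rho|L|^2$.

*Proof.* Use (2), apply Lemma 3 with $\Phi=\mathrm{sub}(t')$, and sum over $t'$. Non-colliding pairs have covariance zero, so the variance is at most $\mathbb E\,C_L$. ∎

The cost of simulating the experiment will be governed by $W_L(\mu)$. Its expectation can be huge, because a recipe may use one rare object many times. The next lemma bounds it with high probability.

**Lemma 5.** Force the coins of a set $\Phi$ to heads, where $0\le|\Phi|\le2K$. With probability at least $1-\beta$, every family satisfies
$$|L|/2\le\mu(L)\le2|L|\qquad\text{and}\qquad W_L(\mu)\le M|L|.$$

*Proof.* Let $\mu_0$ be the weights before forcing, and compute $C_L$ from $\mu_0$. Then $\mu\ge\mu_0$, with equality on objects that do not meet $\Phi$. Let $J_L$ be the $\mu$-weight of the members of $L$ that meet $\Phi$. Lemma 3 gives $\mathbb E J_L\le\rho|L|$.

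Put $\gamma=1/(4K^3)$. By the inequalities of Chebyshev and Markov, except with probability $3K\rho/\gamma^2\le\beta/2$, all families satisfy
$$\big|\mu_0(L)-|L|\big|\le\gamma|L|,\qquad C_L\le\gamma^2|L|^2,\qquad J_L\le\gamma|L|.\tag{3}$$
These inequalities give the bounds on $\mu(L)$. They also give, for every uncertain $u$,
$$\mu_0(\{c\in L:u\in\mathrm{sub}(c)\})\le\gamma|L|,\tag{4}$$
because any two members of this set collide.

Call a recipe *dirty* if some ingredient meets $\Phi$ or collides with another ingredient. Two copies of an object count as two ingredients. Call the other recipes *clean*.

Assume (3). Consider a line with fixed multiset $b$ and index family $L'$. The derivations of the members of $b$ have at most $K(K-1)$ labels in total. By (3) and (4), the objects $c\in L'$ that meet $\Phi$ or collide with a member of $b$ have $\mu$-weight at most
$$K^2\gamma|L'|\le2K^2\gamma\,\mu(L').$$
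So the corresponding recipes $\omega_c$ carry at most a $2K^2\gamma$ fraction of the weight of the line.

By (A3), every dirty recipe arises in this way, and the weights of all lines sum to at most $KW_L(\mu)$. The dirty recipes therefore have total weight at most $2K^3\gamma W_L(\mu)=W_L(\mu)/2$. Thus, under (3), $W_L(\mu)$ is at most twice the weight of the clean recipes.

Cleanliness does not depend on the coins. The ingredient weights of a clean recipe are independent and have mean one. By (A1), the total clean weight has expectation at most $K|L|$. By Markov's inequality, it is at most $2K^2|L|/\beta$ for all families, except with probability $\beta/2$. ∎

### 3.2 Simulation

Choose a polynomially bounded integer $\ell$ with $2^{-\ell}|U|\le\beta$, and put $\sigma=1-2^{-\ell}$. The *damped* experiment uses heads probabilities $\sigma p(u)$, but still gives a present object weight $\mu(t)=1/\pi(t)$. The two experiments can be coupled so that all coins agree with probability at least $1-\beta$.

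Call a value $N_L$ *valid* if $|L|/(16M)\le N_L\le|L|$. Put $B=16M^2$. An outcome *overflows* at $L$ if $W_L(\mu)>BN_L$ or $\mu(L)>BN_L$. When $N_L$ is valid, the bounds of Lemma 5 rule out overflow at $L$.

**Lemma 6.** Suppose we are given values $N_L\in[1/(16M),2^\ell]$, of polynomial bit length, for all families of rank at most $h$.

(i) With an exact oracle, the damped experiment on these ranks can be simulated exactly in expected polynomial time. The simulation aborts precisely when the outcome overflows at one of these families, and otherwise lists the present objects. The same holds with the coins of a given set $\mathrm{sub}(t)$ forced to heads.

(ii) With either kind of oracle, if the values are valid, the undamped, unforced experiment on these ranks can be simulated within total variation distance $3\beta$. The running time is polynomial in the worst case, whether or not the values are valid.

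*Proof.* (i) Proceed by rank. Suppose the present objects of lower rank are known. An object of the current rank is a *candidate* if all members of its multiset $\mathrm{ch}$ are present. We must keep each candidate $t$ independently with probability $\sigma p(t)$.

For each family $L$ of this rank, compute $W_L(\mu)$, and abort if it exceeds $BN_L$. Otherwise draw a Poisson number of independent recipes from the oracle, with mean $2\ell RW_L(\mu)/N_L\le2\ell RB$. Discard the non-canonical recipes.

By Poisson splitting, the numbers of times that different candidates are produced are independent. The number for $t$ is Poisson with mean $\ell\kappa(t)$, where
$$\kappa(t)=2\lambda(t)\prod_{c\in\mathrm{ch}(t)}\mu(c)\ge p(t)$$
by (1). By concavity, $t$ is produced with probability
$$1-e^{-\ell\kappa(t)}\ge(1-e^{-\ell})p(t)\ge\sigma p(t).$$
Keep each distinct produced object $t$ with probability $\sigma p(t)/(1-e^{-\ell\kappa(t)})$. Add the forced objects of this rank. Abort if some $\mu(L)$ exceeds $BN_L$.

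Without overflow, (1) bounds the number of present objects by
$$\sum_t\pi(t)\mu(t)\le2R\sum_L\mu(L)/N_L\le2RKB.\tag{5}$$
Each $p(t)$ is a power of two and is at least $\min\{1,\lambda(t)\}\ge 2^{-\ell}$, so all weights have polynomial bit length. The Poisson variables and the last coins are generated exactly, in expected polynomial time, by lazily comparing a uniform real with computable thresholds.

(ii) Extend the calibration safely by setting $N_L=0$ on higher ranks. Damping costs $\beta$ in total variation. Overflow costs another $\beta$, by Lemma 5.

With an approximate oracle, replace $W_L(\mu)$ by its estimate and use $2BN_L$ as the abort threshold for that estimate. The Poisson means and the expected number of oracle calls are polynomially bounded. Two Poisson laws differ in total variation by at most the difference of their means. Hence an inverse-polynomial $\eta$ and a polynomial time limit together cost at most $\beta$ more. ∎

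### 3.3 Calibration and part (a)

We find valid values rank by rank, with fresh randomness each time. Suppose they are known below rank $h$. Set $N_L=0$ on all ranks at least $h$. This calibration is safe, and $p(t)=1$ on rank $h$.

For $t$ of rank $h$, it follows that $\mu(t)$ is at most the weight of its canonical recipe. By Lemma 5, with probability at least $1-\beta$ every family of rank $h$ satisfies
$$|L|/2\le\mu(L)\le W_L(\mu)\le M|L|.$$

The quantity $W_L(\mu)$ depends only on lower ranks, which we simulate by Lemma 6(ii). With probability at least $1-\beta$, the oracle gives factor-two estimates $\widehat W_L$ for all families of rank $h$. Let $N_L$ be $\widehat W_L/(2M)$ rounded down to a power of two. If nothing failed, this value is valid. In all cases, including aborts, we output a value in $[1/(16M),2^\ell]$, clipping if necessary.

Each rank fails with probability at most $5\beta$. So in worst-case polynomial time we obtain a calibration that is valid with probability at least $1-5K\beta$.

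Now run the experiment once more and output $\mu$ restricted to $L$. By Lemmas 4 and 6, the failure probability in (a) is at most $5K\beta+3\beta+\rho/\varepsilon^2\le\varepsilon$. Taking $f=1$ and a median of independent runs gives the FPRAS.

### 3.4 Part (b)

Fix $\varepsilon=1/2$, so that calibration succeeds with probability at least $3/4$. In the damped experiment put $\tilde\mu(t)=\sigma^{-|\mathrm{sub}(t)|}\mu(t)$. For a present object, this is the reciprocal of its probability of being present. Also $\tilde\mu\le2\mu$.

Define a Markov chain $P$ on $L$. From $t$:

1. Compute a fresh calibration, independently of $t$.
2. Simulate the damped experiment with $\mathrm{sub}(t)$ forced to heads. This conditions on $t$ being present.
3. On overflow, stay at $t$. Otherwise select $t'\in L$ with probability $\tilde\mu(t')/\tilde\mu(L)$.

A step takes expected polynomial time. For any fixed calibration, the probability of not overflowing and selecting $t'$ is
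$$\frac{\Pr[t,t'\text{ present}]}{\Pr[t\text{ present}]\Pr[t'\text{ present}]}\cdot\mathbb E\Big[\frac{\mathbf 1_{\text{no overflow}}}{\tilde\mu(L)}\ \Big|\ t,t'\text{ present}\Big].\tag{6}$$
This expression is symmetric in $t$ and $t'$, even for an invalid calibration. So $P$ is symmetric, and the uniform distribution is stationary.

The first factor of (6) is at least one. For a valid calibration, apply Lemma 5 with $\Phi=\mathrm{sub}(t)\cup\mathrm{sub}(t')$, and couple the damped and undamped coins. With conditional probability at least $1-2\beta$, there is no overflow and $\tilde\mu(L)\le4|L|$. Thus
$$P(t,t')\ge\frac34\cdot\frac{1-2\beta}{4|L|}\ge\frac1{8|L|}.$$
After $m$ steps from the known member of $L$, the distribution $d_m$ of the chain is within total variation distance $(7/8)^m$ of uniform.

It remains to remove this error. The matrix $P$ is rational and can be computed exactly in time $2^{\mathrm{poly}(K)}$. To do so, enumerate the random bits of the calibration. Then enumerate the non-overflowing sets of present objects, which have polynomial size by (5). The probability of each such set is a product of at most $|U|$ rational factors.

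Consequently there is a polynomial $q=q(K)$ such that $d_m$ can be computed, and the distribution below sampled, in expected time $2^q\,\mathrm{poly}(m)$. Put $\theta=2^{-q}$. Choose a polynomially bounded $m$ with $(7/8)^m\le\theta2^{-\ell}\le\theta/|L|$.

With probability $1-\theta$, output the state of the chain after $m$ steps. With probability $\theta$, compute $d_m$ and output $t$ with probability
$$\frac{1/|L|-(1-\theta)d_m(t)}{\theta}.$$
These numbers sum to one. They are nonnegative because $d_m(t)\le(1+\theta)/|L|$. The output is exactly uniform, and the expected time is polynomial. ∎

## 4. Graphs: proof of Theorems A and B

Let $\mathcal C$ be the class of planar graphs, with $k=2$, or the class of graphs of treewidth at most $k$. Graphs are simple. We use these known facts.

- $\mathcal C$ contains the complete graph on $k+1$ vertices. It is closed under minors and under gluing along cliques of size at most $k$.
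- $\mathcal C$ has polynomial-time recognition and canonical forms; the latter hold for every class excluding a minor [18]. A list of distinguished vertices can be encoded by pendant vertices.
- A 3-connected planar graph has exactly two embeddings in the oriented sphere (Whitney).
- Let $a_{f,e}$ be the number of rooted 3-connected planar maps with $f$ vertices and $e$ edges. It is computable in polynomial time, and a uniform such map can be sampled in expected polynomial time [23, 4, 15].

The decompositions below are versions of the classical ones of Tutte [26] and of Arnborg, Corneil and Proskurowski [27].

### 4.1 Objects and recipes

A *piece* is a graph $G$ with an ordered list $X$ of $s\le k$ distinct vertices, its *boundary*, such that:

- $X$ is independent, and every vertex of $X$ has a neighbour;
- the *interior* $G-X$ is nonempty and connected;
- the graph $G^+$ obtained by making $X$ a clique lies in $\mathcal C$.

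The *size* of a piece is its number of interior vertices. Isomorphisms must preserve the boundary list.

For $0\le s\le k$ and $1\le j\le n$, the family $L_{s,j}$ consists of the isomorphism classes of pieces with $s$ boundary vertices and size $j$. It has rank $j$. It is nonempty: join the boundary to one end of a path.

One further family $L_*$, of rank $n+1$, consists of all unlabelled $n$-vertex graphs in $\mathcal C$. We tag its members, so all families are disjoint. Its recipes are the multisets of pieces with empty boundary and total size $n$. Their product is the disjoint union.

A *frame* has vertices $1,\dots,f$ with $f>s$, and boundary $X=(1,\dots,s)$. It has a set of edges and a set of *sites*, which are vertex sets of size at most $k$. No edge or site is contained in $X$. We allow two kinds of frame.

- A **small frame** has $f=s+1$, and each boundary vertex lies in an edge or a site.
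- A **large frame** is allowed only for planar graphs with $s=2$. It consists of a rooted 3-connected planar map $H$ with root edge $1\to2$, whose other vertices are numbered by a fixed traversal rule. Each non-root edge of $H$ is declared an edge, a site, or both. Each non-boundary vertex is declared a singleton site or not.

A recipe for $L_{s,j}$ consists of a frame and, at each site $Y$, a nonempty multiset of pieces with $|Y|$ boundary vertices. The sizes of these ingredients must sum to $j-(f-s)$. The product $G$ is obtained by identifying the boundary of each ingredient with its site, in increasing order.

The product belongs to $L_{s,j}$. Indeed, $G^+$ is a subgraph of the graph obtained by gluing the graphs $c^+$, for the ingredients $c$, onto a complete graph on $s+1$ vertices or onto $H$. Every boundary vertex has a neighbour. For a small frame, the interior is connected through vertex $f$. For a large frame, it is connected because $H-X$ is connected and no site lies in $X$.

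The interiors of the ingredients are exactly the components of $G-\{1,\dots,f\}$. Their neighbourhoods are their sites.

**Lemma 7.** Every piece has a recipe, and one can be found in polynomial time.

*Proof.* Let $X\subsetneq F\subseteq V(G)$. Obtain $G_F$ from $G^+$ by making $N(D)$ a clique for every component $D$ of $G-F$. Call $F$ *good* if $G_F\in\mathcal C$ and every such $N(D)$ has size at most $k$.

If $F$ is good, each $D$ with its incident edges forms a piece with boundary $N(D)$. Also $N(D)\not\subseteq X$, because $G-X$ is connected. So a good set gives a recipe if $|F|=s+1$. In the planar case with $s=2$, it also gives a recipe if $G_F[F]$ is 3-connected.

*Treewidth at most $k$.* Root a width-$k$ tree decomposition of $G^+$ at a bag containing $X$. The bags meeting the interior form a subtree. Its top bag contains an interior vertex $v$. It also contains $X$, since each boundary vertex occurs both in the root bag and in that subtree.

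Thus $F=X\cup\{v\}$ can be made a clique without leaving $\mathcal C$. A component with $|N(D)|=k+1$ would then give a complete minor on $k+2$ vertices. So $F$ is good, and we find it by trying every $v$.

*Planar, $s\le1$.* Take $F=X\cup\{v\}$, where $v$ is adjacent to the boundary vertex if there is one. Then $G_F=G$.

*Planar, $s=2$.* Start with the good set $F=V(G)$. Suppose $F$ is good, $|F|\ge4$, and $H=G_F[F]$ is not 3-connected. We find a smaller good set.

The graph $H-X$ is connected, and both boundary vertices have neighbours in it. Hence no subset of $X$ separates $H$. Take an inclusion-minimal separator $Y$ with $|Y|\le2$; then $Y\not\subseteq X$. Since $X$ is a clique of $H$, some component $C$ of $H-Y$ avoids $X$. Put $F'=F\setminus C$, so that $X\subsetneq F'$.

Every component of $G-F'$ is either a component of $G-F$ or has its neighbourhood in $Y$. So it suffices to show that $G_F$ stays planar when $Y$ is made a clique. This is trivial if $|Y|=1$.

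If $|Y|=2$, minimality implies that each component $C'$ of $H-Y$ is adjacent to both vertices of $Y$. Hence each graph $H[C'\cup Y]$, with the edge on $Y$ added, is a minor of $H$. Gluing these graphs along that edge shows that $H$ plus the edge is planar. Gluing back the graphs $G_F[D\cup N(D)]$ preserves planarity.

So $F'$ is good. Repeat until $|F|=3$ or $H$ is 3-connected. ∎

The canonical recipe of a piece is the output of this deterministic procedure on its canonical form. A member of $L_*$ has only one recipe. Let $\mathrm{ch}(t)$ be the ingredients of the canonical recipe. Every frame uses an interior vertex, so a derivation has at most $n+1$ nodes. Take $K=(n+k+2)^{k+1}$.

### 4.2 The four conditions

**(A1).** We show that a piece $G$ has at most $n+2$ recipes. A recipe is determined by the placement of its numbered frame vertices in $G$, together with the map $H$ if the frame is large. The edges, sites and ingredients can then be read from $G$. A small frame has at most $n$ placements.

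Consider a large frame, with boundary $(x,y)$. We claim that an interior vertex $v$ is a frame vertex exactly when $G^+$ has three internally disjoint $v$–$x$ paths and also three internally disjoint $v$–$y$ paths.

If $v$ is a frame vertex, these paths exist in $H$, and missing edges can be routed through ingredients. Otherwise $v$ lies inside an ingredient. Its site has at most two vertices and omits $x$ or $y$, so it separates $v$ from the omitted vertex. This proves the claim.

Thus $G$ determines the set of frame vertices, and hence the graph $H$. Each of the two embeddings of $H$ determines the numbering. So at most two recipes have a large frame.

**(A2).** Let $L_i$ be the unique family containing $u_i$. If one of the nodes is the root, then $r=1$ and $L_1=L$, and the bound is trivial.

Otherwise, for each counted object $t$, fix suitable nodes of its derivation. Their interiors are disjoint, pairwise non-adjacent, connected vertex sets of the graph $t$. The $i$th is attached along an ordered list $Y_i$.

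Replace each $u_i$ by an arbitrary $u_i'\in L_i$. The resulting graph $t'$ belongs to $L$, because each recipe above the replaced nodes remains a recipe for the same family. In $t'$, mark each list $Y_i$ and one interior vertex of each $u_i'$.

The marked graph determines $u_i'$: its interior is the component of $t'-Y_i$ containing the marked vertex. It also determines $t$, by putting the pieces $u_i$ back. So distinct tuples $(t,u_1',\dots,u_r')$ give non-isomorphic marked graphs. Each $t'$ has at most $K^r$ markings. Therefore
$$\#\{\text{counted }t\}\cdot\prod_i|L_i|\le K^r|L|.$$

**(A3).** To form a line, fix everything in a recipe except one ingredient, and let that ingredient range over its family. A recipe lies on at most $n$ such lines.

**(A4).** The oracle is exact. Write $|c|$ for the size of a piece. Compute the following power series up to degree $n$, with $c$ ranging over the pieces in the support of $w$:
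$$M_s(\xi)=\prod_{c\text{ with }s\text{ boundary vertices}}\big(1-w(c)\xi^{|c|}\big)^{-1}.$$
They count weighted multisets by total size. Hence $W_{L_*}(w)=[\xi^n]M_0$, and $W_{L_{s,j}}(w)$ is the coefficient of $\xi^j$ in
$$\sum_{\text{small frames}}\xi\prod_{\text{sites }Y}(M_{|Y|}-1)\;+\;\sum_{f,e}a_{f,e}\,(\xi M_1)^{f-2}(2M_2-1)^{e-1}.$$
The second sum occurs only in the planar case with $s=2$. The number of small frames depends only on $k$.

To sample a recipe, use the recursive method [24]. Choose a summand proportionally to its coefficient, and choose a uniform map if the frame is large. Then split the degree among successive factors proportionally to the corresponding products of coefficients. Inside $M_s$, this chooses the multiplicity of each piece. An edge of $H$ that receives a nonempty multiset is also made a frame edge with probability $1/2$.

Apply Theorem 1 to $L_*$, starting from the edgeless graph, and to $L_{0,n}$, starting from a path. This proves Theorems A and B. ∎

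## 5. Subtrees: proof of Theorem C

### 5.1 The local oracle

**Lemma 8.** Let $A_1,\dots,A_d$ be nonempty subsets of an explicit finite set $S$ with positive rational weights $w$. Let $\mathcal B$ be the set of distinct multisets $\{c_1,\dots,c_d\}$ with $c_i\in A_i$. Give a multiset with multiplicities $b_c$ the weight $\prod_c w(c)^{b_c}$. Then the total weight of $\mathcal B$ has an FPRAS. We can also sample proportionally to weight, within total variation distance $\eta$, in time polynomial in the input length and $1/\eta$.

This is a weighted form of Postnikov's correspondence between lattice points and simplices of a root polytope [25, §12], and we include a proof. Much more general counting results for explicit polymatroids are now known [9].

*Proof.* Put $A_0=S$. Form the bipartite graph on $\{0,\dots,d\}\sqcup S$ with an edge $ic$ whenever $c\in A_i$. Call $1,\dots,d$ the *slots*. Let $m=d+|S|$, and represent the edge $ic$ by $e_i+e_c\in\mathbb R^m$, where $e_0=0$. The linear bases among these vectors are the spanning trees, and each has determinant $\pm1$.

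Let $\Gamma$ be the cone generated by the vectors, and let
$$Q=\Big\{y\in\Gamma:\sum_{c\in S} y_c/w(c)\le1\Big\}=\mathrm{conv}\big(\{0\}\cup\{w(c)(e_i+e_c):0\le i\le d,\ c\in A_i\}\big).$$

Give the $j$th edge cost $2^j$. No cycle has alternating cost zero, so every point of $\Gamma$ has a unique cheapest nonnegative representation. The optimal bases $\tau$ of this linear program form a regular triangulation of $\Gamma$. The cone of $\tau$ meets $Q$ in a simplex of volume
$$\frac1{m!}\prod_c w(c)^{b^\tau_c+1},\qquad\text{where } b^\tau_c=\deg_\tau(c)-1.\tag{7}$$

We claim that $\tau\mapsto b^\tau$ is a bijection from the trees of the triangulation to $\mathcal B$. Root $\tau$ at $0$. Each slot $i$ has a parent in $A_i$, and each $c$ has $b_c^\tau$ children. So $b^\tau\in\mathcal B$.

Given $b\in\mathcal B$, put $\alpha=1/(|S|+1)$. Define $y$ by $y_i=1$ and $y_c=b_c+\alpha$. Then $y\in\Gamma$. It suffices to show that $y$ lies in the cone of $\tau$ only if $b^\tau=b$, and lies in its interior whenever $b^\tau=b$.

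For a vertex $v\ne0$, consider the subtree of $\tau$ rooted at $v$. Let $n_v$ be its number of elements of $S$. Let $\delta_v$ be the sum of their multiplicities $b_c$, minus its number of slots. In the representation of $y$ in the basis $\tau$, the edge from $v$ to its parent has coefficient
$$\delta_v+\alpha n_v\quad\text{if }v\in S,\qquad -(\delta_v+\alpha n_v)\quad\text{if }v\text{ is a slot}.$$

Suppose all coefficients are nonnegative. By integrality, $\delta_c\ge0$ for $c\in S$ and $\delta_i\le-1$ for slots $i$; a leaf slot has $\delta_i=-1$ by definition. But $\delta_i=-1+\sum\delta_c$, summed over the children of $i$, and the values $\delta_c$ of the children of $0$ sum to zero. Hence all $\delta_c=0$ and all $\delta_i=-1$. This says that $b=b^\tau$.

Conversely, if $b=b^\tau$, the coefficients are $\alpha n_c>0$ and $1-\alpha n_i>0$. This proves the claim.

By (7), the total weight of $\mathcal B$ is $m!\,\mathrm{vol}(Q)/\prod_cw(c)$. A uniform point of $Q$ lies in the simplex of $\tau$ with probability proportional to the weight of $b^\tau$. Linear programming finds that simplex.

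For a full-dimensional rational polytope given by generators, there is an FPRAS for the volume, and a polynomial-time sampler with inverse-polynomial total variation error [13, 19]. Polynomially many bits of the sampled point suffice, since all the simplices have vertices of polynomial bit length. ∎

### 5.2 The system

Root $T$ arbitrarily, and let $n=|T|\ge2$. For each vertex $v$, let $L_v$ be the set of rooted isomorphism classes of subtrees whose top vertex is $v$. Tag each object with the depth of $v$, and give it rank $n-\mathrm{depth}(v)$. Families at the same depth may overlap.

Let $\mathrm{ch}(t)$ be the multiset of branches at the root of $t$, tagged with the next depth. The canonical derivation of $t$ then has the shape of $t$ itself. Each $t\in L_v$ has the single recipe $\mathrm{ch}(t)$.

If $v$ has children $v_1,\dots,v_d$, the recipes for $L_v$ are the multisets whose members can be assigned to distinct children, with a member assigned to $v_i$ lying in $L_{v_i}$. Membership is therefore decidable by dynamic programming with bipartite matching [21]. Take $K=n^2$. Condition (A1) is immediate.

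**(A2).** For each counted $t\in L_v$, fix the $r$ nodes and an embedding of $t$ in $T$ with top vertex $v$. The nodes map to incomparable vertices $x_1,\dots,x_r$, with $u_i\in L_{x_i}$.

Replace each $u_i$ by any member of $L_{x_i}$, and mark the $r$ nodes. There are at least $\prod_i z(u_i)$ choices, and each gives a member of $L_v$. The marked tree determines the replacements and $t$. Each member of $L_v$ has at most $n^r$ markings, which proves (A2).

**(A3).** Fix a child $v_i$ and a multiset $b$ assignable to the other children. The recipes $b+c$ with $c\in L_{v_i}$ form a line. Every recipe and ingredient arise in this way. A line through a given recipe is determined by $i$ and $c$, so there are at most $n^2$ of them.

**(A4).** Apply Lemma 8 with $A_i=(L_{v_i}\cap\mathrm{supp}\,w)\cup\{\bot\}$. The blank symbol $\bot$ has weight one and stands for an unused child.

### 5.3 Forgetting the root

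For $t\in L_v$, let $\bar t$ be its unrooted isomorphism class. Let $m(t)$ be the number of pairs $(v',t')$ with $t'\in L_{v'}$ and $\bar t'=\bar t$. Then $1\le m(t)\le n^2$, and we can compute $m(t)$ by testing every rooting at every vertex. In particular, $\sum_v|L_v|\le n^2s(T)$.

Apply Theorem 1(a) to each $L_v$ with accuracy $\varepsilon'$, obtaining weights $\mu_v$. For a set $\mathcal A$ of isomorphism classes of subtrees, put
$$E(\mathcal A)=\sum_v\ \sum_{t\in L_v,\ \bar t\in\mathcal A}\frac{\mu_v(t)}{m(t)}.$$
For each fixed $\mathcal A$, except with probability $n\varepsilon'$,
$$\big|E(\mathcal A)-|\mathcal A|\big|\le\varepsilon'n^2s(T).\tag{8}$$
Let $\varepsilon'$ be a sufficiently small constant times $\varepsilon/n^2$. Taking $\mathcal A$ to be the set $\mathcal A_0$ of all classes gives the FPRAS.

To sample, choose $(v,t)$ proportionally to $\mu_v(t)/m(t)$ and output $\bar t$. If all weights vanish, output a single vertex. Given nonzero weights, the output lies in $\mathcal A$ with probability $E(\mathcal A)/E(\mathcal A_0)$.

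Apply (8) to $\mathcal A$ and to $\mathcal A_0$. The unconditional probability of an output in $\mathcal A$ is then within $O(n^2\varepsilon')\le\varepsilon$ of $|\mathcal A|/s(T)$. This holds for every $\mathcal A$, which proves Theorem C. ∎
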